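\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}

\title[Nonuniqueness with measure vorticity]
{Nonuniqueness for the continuity equation with nonnegative measure vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a divergence-free vector field on \([0,1]\times\R^2\) whose vorticity at each time is a probability measure on the unit disc, and for which the continuity equation has two different bounded nonnegative solutions with the same initial datum. The field can be taken in \(L^\infty_tL^q_x\) for any prescribed \(2<q<\infty\). Thus the uniqueness theory for integrable vorticity does not extend to measures, even if they have one sign and locally finite kinetic energy. The vorticity is a limit of vortex sheets whose strengths have the structure of Riesz products. They stir the fluid on arbitrarily many scales with a single unit of circulation.
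\end{abstract}

\maketitle

\section{Introduction}

In the plane, a divergence-free field that vanishes at infinity is recovered from its vorticity \(\omega\) by
\begin{equation}
 \label{eq:BS}
 u=\nabla^\perp\psi,\qquad \psi=\frac1{2\pi}\log\abs{\,\cdot\,}*\omega .
\end{equation}
The gradient of \(u\) is therefore a singular integral of \(\omega\). If \(\omega\) is a finite measure, \(\nabla u\) need not be one. This is the regularity of vortex sheets. Compactly supported nonnegative measures with \(u\in L^2_{\rm loc}\) are the basic data for which Delort \cite{Delort} solved the Euler equations.

Does such a field determine the motion of a passive density? In other words, are bounded solutions of
\begin{equation}
 \label{eq:CE}
 \partial_t\rho+\operatorname{div}(u\rho)=0
\end{equation}
unique when the vorticity is a measure of bounded mass? We show that they are not.

\subsection{The uniqueness problem}

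For divergence-free fields, uniqueness was proved by DiPerna and Lions \cite{DL} when \(\nabla u\) is integrable, and by Ambrosio \cite{Ambrosio} when it is a measure. Bouchut and Crippa \cite{BC} constructed a unique Lagrangian flow when \(\nabla u\) is a singular integral of an \(L^1\) function. Crippa, Nobili, Seis and Spirito \cite{CNSS} proved uniqueness of bounded integrable solutions of \eqref{eq:CE} in that class. These results cover integrable vorticity.

The case of measures was left open in \cite{BC}, see also the survey \cite{AC}. Nguyen \cite{Nguyen} showed that uniqueness of the flow can fail if the entries of \(\nabla u\) are general singular integrals of measures. That example is autonomous and does not address the relation \eqref{eq:BS}. Indeed, for bounded autonomous planar fields with measure vorticity, uniqueness holds by results of Alberti, Bianchini and Crippa \cite{ABC1,ABC2}. To our knowledge the time-dependent case has remained undecided, with or without a sign condition.

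\subsection{Riesz products}

The idea of reusing one unit of mass on many scales appears in Pham's study of Sobolev martingales \cite[Lemma~5.1 and Section~6.2]{Pham}. There each new oscillation is multiplied by the current value of a positive martingale, as in a classical Riesz product, and is accompanied by a correction adapted to a linear constraint. Positivity survives, so arbitrarily many generations of oscillations fit into a fixed \(L^1\) norm.

The strength of our vortex sheet has a similar product structure. A small piece of the sheet performs a motion whose speed is proportional to the strength produced by all larger pieces. Our linear constraint says that fluid crosses the sheet at a rate proportional to the strength. It makes a positive volume of fluid pass through every scale near the sheet, slowly enough to be stirred on each of them.

Two other ingredients are classical. The stirring is the Stokes drift of an irrotational oscillation \cite{Stokes}. Its effect is measured by a small negative moment of the distance between two particles, as in the theory of random flows \cite{BS,BCZG}.

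\section{Absorbing sheets}
\label{sec:sheets}

We identify \(\R^2\) with \(\mathbb C\) and write \(v^\perp=iv\) and \(\jb x=1+\abs x\). Solutions of \eqref{eq:CE} are distributional and weakly continuous in time.

Let \(D\) be a smooth Jordan domain with positively oriented boundary \(\Gamma\) and outer normal \(n\). For functions on \(\Gamma\), a prime denotes the derivative in arclength. A \emph{sheet} is a measure \(\omega\) on \(\Gamma\) with a smooth density \(\gamma\), called its strength. Its velocity \eqref{eq:BS} is smooth up to \(\Gamma\) from either side, and \(u\cdot n=-\psi'\) on both sides. On \(\Gamma\), the letter \(u\) means the trace from \(D\).

\begin{definition}
Fix \(0<\kappa<1\). Let \(D(t)\) be a smooth family of domains with outer normal velocity \(V\). Its \emph{absorbing sheet} is defined by \(V-u\cdot n=\kappa\gamma\), that is,
\begin{equation}
 \label{eq:sheet}
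 \kappa\gamma-\psi'=V .
\end{equation}
\end{definition}

\begin{lemma}
 \label{lem:sheet}
 Equation \eqref{eq:sheet} has a unique smooth solution. It depends smoothly on \(\Gamma\) and \(V\), and \(\kappa\,\omega(\Gamma)=\frac{d}{dt}\abs{D(t)}\). If \(\gamma>0\), every trajectory meets the sheet at most once, passing into \(D\). In that case the flow carries the measure \(\kappa\,\omega_t(dx)\,dt\) on crossing points, at any given time, to a measure bounded by Lebesgue measure.
\end{lemma}

\begin{proof}
 In the arclength parametrization, the operator in \eqref{eq:sheet} is the invertible Fourier multiplier \(\kappa+\frac i2\operatorname{sgn}\xi\) plus a smoothing operator. It suffices to prove injectivity. Suppose \(V=0\). Integration gives \(\omega(\Gamma)=0\). Multiplication by \(\psi\) then gives \(\int\abs{\nabla\psi}^2=-\int\psi\,d\omega=0\), so \(\gamma=0\). The formula for the mass follows by integrating \eqref{eq:sheet}. Finally, \(\kappa\gamma\) is the inward flux through the moving boundary, and the flow preserves area on either side.
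\end{proof}

\subsection{Main results}

\begin{theorem}
 \label{thm:main}
 Let \(0<\delta_0<1\) and \(2<q<\infty\). There is a weakly measurable family of probability measures \((\omega_t)_{0\le t\le1}\) on the unit disc with the following properties.
 \begin{enumerate}
 \item We have \(\omega_t(B(x,r))\le Cr^{1-\delta_0}\) for all \(t,x,r\), and the field \(u\) given by \eqref{eq:BS} belongs to \(L^\infty(0,1;L^q(\R^2))\).
 \item Equation \eqref{eq:CE} has compactly supported solutions \(\rho,\tilde\rho\) with values in \([0,1]\) such that \(\rho(0)=\tilde\rho(0)\ne0\) and \(\rho(1)\tilde\rho(1)=0\).
 \end{enumerate}
\end{theorem}

In particular, \(\rho-\tilde\rho\) is a bounded solution that starts from zero and does not conserve its \(L^2\) norm. Thus \(u\) also lacks the renormalization property. The proof, completed in Section~\ref{sec:proof}, rests on three results.

\begin{enumerate}
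\item \textbf{A stroke.} There is an arbitrarily small closed motion of the boundary of a half-plane whose potential flow stretches every direction on average (Proposition~\ref{prop:stroke}).
\item \textbf{The product structure.} Such motions can be superposed on arbitrarily many scales so that the absorbing sheet remains a probability measure (Proposition~\ref{prop:factor}).
\item \textbf{Separation.} When the motions are placed at random, two nearby particles are unlikely to recede from the sheet without separating from each other (Proposition~\ref{prop:tail}).
\end{enumerate}

\section{A stroke with positive mean stretching}
\label{sec:stroke}

A \emph{stroke} is a smooth family \((\Phi_s)_{0\le s\le1}\) of area-preserving diffeomorphisms of \(\R^2\), compactly supported in \(B(0,1)\) and equal to the identity for \(s\) near \(0\) and \(1\). Write \(\partial_s\Phi_s=(\nabla^\perp H_s)\circ\Phi_s\) with \(H_s\) supported in \(B(0,1)\).

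Let \(\Hp\) be the upper half-plane, and let \(\phi_s\) be the bounded harmonic function on \(\Phi_s(\Hp)\) with boundary values \(H_s\). The normal component of \(\nabla^\perp\phi_s\) is that of the moving boundary. Its flow from \(s=0\) to \(s=1\) is therefore an area-preserving diffeomorphism \(S=(S_1,S_2)\) of \(\overline\Hp\). For \(\xi\in\Hp\) and a unit vector \(v\), put
\[
 J(\xi,v)=2\log\frac{S_2(\xi)}{\xi_2}-\log\abs{DS(\xi)v}.
\]
Odd reflection outside the unit disc gives \(\nabla^j\phi_s=O(\jb\xi^{-1-j})\). Hence \(S(\xi)-\xi=O(\jb\xi^{-2})\), while \(DS-I\) and \(J\) are \(O(\jb\xi^{-3})\). Conjugation by the reflection \(m\) in the vertical axis gives the \emph{mirror stroke}, whose function is \(J^*(\xi,v)=J(m\xi,mv)\).

\begin{proposition}
 \label{prop:stroke}
 For every \(a>0\) there are \(c_0>0\) and a stroke such that \(\norm{\Phi_s-\mathrm{id}}_{C^6}+\norm{H_s}_{C^6}\le a\) for all \(s\), and
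 \[
  \frac12\int_\Hp\bigl(J(\xi,v)+J^*(\xi,v)\bigr)\,d\xi\le-4c_0
  \qquad\text{for every unit vector }v .
 \]
\end{proposition}

\begin{proof}
 The first term of \(J\) has integral zero. Indeed, its integral over a half-disc \(E\) of radius \(R\) is twice the difference of the integrals of \(\log\xi_2\) over \(S(E)\) and \(E\). These sets differ within an annulus of width \(O(R^{-2})\).

 For the second term put \(B=DS-I\). When \(B\) is small,
 \begin{equation}
 \label{eq:log}
  \log\abs{v+Bv}=v\cdot Bv+\tfrac12\bigl((v^\perp\cdot Bv)^2-(v\cdot Bv)^2\bigr)+O(\abs B^3).
 \end{equation}
 Since \(S\) preserves the real axis, \(\int v\cdot Bv=v_1v_2\int\partial_2S_1\). This term cancels between \(J\) and \(J^*\). We will make the quadratic term positive.

 Take real \(f,g\in C_c^\infty(-1,1)\) and extend them to functions in \(C_c^\infty(B(0,1))\). Choose \(\alpha_1,\alpha_2\in C_c^\infty(0,1)\) with \(\int\alpha_1\alpha_2'=1\). Let \(\Phi_s\) be the flow of \(\nabla^\perp f\) for time \(\epsilon\alpha_1(s)\), composed with the flow of \(\nabla^\perp g\) for time \(\epsilon\alpha_2(s)\). The map \(S\) is also generated by the stream function \((\phi_s-H_s)\circ\Phi_s\) on the fixed domain \(\Hp\). This function solves a Dirichlet problem that depends smoothly on \(\epsilon\) and is the homogeneous problem for the Laplacian outside the unit disc. Thus \(S\) is smooth in \(\epsilon\), and its \(\epsilon\)-derivatives have the decay stated above.

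 Let \(F,G\) be holomorphic on \(\Hp\), with real parts the Poisson integrals of \(f,g\). Put \(X=\nabla^\perp\operatorname{Re}F\) and \(Y=\nabla^\perp\operatorname{Re}G\). On compact subsets of \(\Hp\),
 \[
  \nabla^\perp\phi_s=\epsilon(\alpha_1'X+\alpha_2'Y)+\epsilon^2W_s+O(\epsilon^3)
 \]
 with \(W_s\) irrotational. Two iterations of the flow equation show that \(S\) has no term of order \(\epsilon\). The coefficient of \(\epsilon^2\) is
 \[
  \int_0^1W_s\,ds+X\cdot\nabla Y-Y\cdot\nabla X
  =\int_0^1W_s\,ds+\nabla^\perp\operatorname{Im}(F'\overline{G'}).
 \]
 This coefficient is divergence-free and tangent to the real axis. Consequently
 \begin{equation}
 \label{eq:drift}
  B=\epsilon^2\nabla\nabla^\perp\varphi+O(\epsilon^3\jb\xi^{-3}),\qquad
  \Delta\varphi=4\operatorname{Im}(F''\overline{G''}),\qquad \varphi|_\R=0 .
 \end{equation}
 Performing several strokes in succession adds their functions \(\varphi\).

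 As \(f,g\) range over the real functions in \(C_c^\infty(\R)\), the functions \(\operatorname{Im}(F''\overline{G''})\) span a dense subspace of real \(L^2(\Hp)\). To see this, let \(w\) be orthogonal to all of them. The bound \(\abs{F''}\lesssim\jb\xi^{-2}\) involves only a Schwartz seminorm of \(f\), so orthogonality extends to real Schwartz functions. We may then take \(F''(z)=\int_0^\infty p(\sigma)e^{i\sigma z}d\sigma\) with any complex \(p\in C_c^\infty(0,\infty)\), and similarly for \(G''\). Replacing \(p\) by \(ip\) gives \(\int wF''\overline{G''}=0\). With \(\widehat w\) the Fourier transform in the first variable, it follows that
 \[
  \int_0^\infty\widehat w(\tau-\sigma,y)e^{-(\sigma+\tau)y}\,dy=0
  \qquad\text{for almost all }\sigma,\tau>0 .
 \]
 Uniqueness for the Laplace transform gives \(w=0\).

 Let \(Q_v(\varphi)=\int_\Hp(\partial_v^2\varphi)^2-(\partial_v\partial_{v^\perp}\varphi)^2\). Choose a nonzero \(\varphi_0\in C_c^\infty(\Hp)\) that is radial about some point. Plancherel's theorem gives \(Q_v(\varphi_0)=(\frac38-\frac18)\norm{\Delta\varphi_0}_2^2\) for every \(v\). For the functions under consideration, which vanish on \(\R\), integration by parts gives \(\norm{\nabla^2\varphi}_2=\norm{\Delta\varphi}_2\). By density, some finite sum \(\varphi\) of the functions in \eqref{eq:drift} has \(\min_vQ_v(\varphi)>0\). A dilation puts the supports of all the \(f,g\) involved in \((-1,1)\) and preserves this inequality. By \eqref{eq:log} and \eqref{eq:drift},
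 \[
  \int_\Hp(J+J^*)\,d\xi=-\tfrac12\epsilon^4\bigl(Q_v(\varphi)+Q_{mv}(\varphi)\bigr)+O(\epsilon^5)
 \]
 uniformly in \(v\). Take \(\epsilon\) small.
\end{proof}

\section{Sheets with strokes on many scales}
\label{sec:product}

We use a stroke from Proposition~\ref{prop:stroke}, with \(a\) a small absolute constant. After \(a\) we choose a large number \(\Lambda\) and put
\[
 \kappa=\Lambda^{-6},\qquad T=3\pi/\kappa .
\]
The smallest scale \(\ell_*<\Lambda^{-3}\) will eventually tend to zero. In this section and the next, constants are independent of \(\Lambda\), \(\ell_*\) and the configuration. Through Proposition~\ref{prop:factor} they are also independent of \(a\).

A \emph{patch} \(P\) has a centre \(c\), a size \(\ell\), a rotation \(O\), a phase \(s\in[0,1]\), and a stroke \(\Phi\), which is the chosen one or its mirror. Put
\[
 \Psi_P(x)=c+\ell O\Phi_s\bigl(O^{-1}(x-c)/\ell\bigr),\qquad
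 q_P(x)=\frac{\ell}{\ell+\abs{x-c}} .
\]
For pairs \(A=(x,r)\) and \(B=(c,\ell)\) consisting of a point and a length, define
\[
 \Theta(A,B)=\frac{r+\ell+\abs{x-c}}{\min(r,\ell)},\qquad
 k(A,B)=\min\Bigl(1,\frac\ell r\Bigr)\Bigl(\frac{\ell}{r+\ell+\abs{x-c}}\Bigr)^{3/2}.
\]
The triangle inequality gives \(\Theta(A,A')\le\Theta(A,B)\Theta(B,A')\). In these expressions a patch stands for its pair \((c,\ell)\).

\begin{definition}
For \(0\le t\le T\), let \(D_0\) be the disc about the origin of area \(\pi+\kappa t\). A \emph{configuration} is a list of patches \(P_1,\ldots,P_M\) with \(1/\Lambda\ge\ell_1>\dots>\ell_M\ge\ell_*\) and \(c_j\in\partial D_{j-1}\), where \(D_j=\Psi_{P_j}(D_{j-1})\). It is \emph{sparse} if \(\Theta(P_i,P_j)\ge\Lambda\) for \(i\ne j\).
\end{definition}

A configuration moves as follows. Sizes, rotations and strokes are fixed. Once the motion of \(D_{j-1}\) is known, its absorbing sheet defines \(\gamma_{j-1}\), \(\psi_{j-1}\) and \(u_{j-1}\), and we set
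\begin{equation}
 \label{eq:motion}
 \dot c_j=(u_{j-1}+\kappa\gamma_{j-1}n)(c_j),\qquad
 \dot s_j=\lambda_{P_j}:=\gamma_{j-1}(c_j)/\ell_j .
\end{equation}
The first equation keeps \(c_j\) on \(\Gamma_{j-1}=\partial D_{j-1}\). The second is the predictable multiplier of the Riesz product. Every \(D_j\) has area \(\pi+\kappa t\), so every sheet has mass one. The strength \(\gamma_0\) is constant on the circle, and \(u_0=0\) in \(D_0\).

Symbols \(D,\Gamma,\gamma,\omega,u\) without an index refer to the whole list, and \(d(x)\) is the distance from \(x\) to \(\Gamma\). A superscript \(r\) refers to the list of patches of size greater than \(r\), which is again a configuration. We write \(x^r\) for the preimage of \(x\) under the composition of the remaining maps.

\begin{lemma}[Geometry]
 \label{lem:geom}
 There is an absolute constant \(r_0>0\) such that every sparse configuration has the following properties.
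 \begin{enumerate}
 \item We have \(\abs{x^r-x}\lesssim ar\). For \(r\le r_0\) and \(x\in\Gamma^r\), the set \(\Gamma^r\cap B(x,100r)\) is one arc. After dilation by \(1/r\), its curvature has \(C^2\) norm \(O(a+r_0)\).
 \item For \(\sigma\le R\), the part of \(\Gamma\) in a disc of radius \(R\) is covered by \(C(R/\sigma)^{1.01}\) discs of radius \(\sigma\).
 \item Let \(\Omega\) be either component of \(\R^2\setminus\Gamma\). A circle of radius at most \(r_0\) centred on \(\Gamma\) meets \(\Omega\) in angular measure at most \(\pi/0.95\). Any \(x,y\in\Gamma\) are joined in \(\Omega\) by a path of length \(O(\abs{x-y})\) on which \(d\) is comparable to the arclength to the nearer endpoint.
 \item For every \(x\), all \(r\le R\) and \(0<\eta\le1\),
 \[
  \sum_{\substack{r<\ell_P\le2r\\ q_P(x)\le\eta}}q_P(x)^{4/3}\lesssim\eta^{1/4},\qquad
  \sum_{r<\ell_P\le R}q_P(x)^{4/3}\lesssim1+\frac{\log(R/r)}{\log\Lambda}.
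 \]
 \end{enumerate}
\end{lemma}

\begin{proof}
 Patches with sizes in \((r,2r]\) have disjoint supports. After dilation by \(1/r\), their composition is \(O(a)\)-close to the identity in \(C^6\). Summing displacements gives the bound on \(x^r\). If \(N(r)\le1\) is the largest curvature norm in (1), then \(N(r/2)\le(\frac12+Ca)N(r)+Ca\), where the factor \(\frac12\) comes from the change of scale. A single nearly straight arc remains one in the disc of half the radius. Since \(\Gamma^r\) is a circle for \(r\ge1/\Lambda\), induction proves (1).

 It follows that for \(x\in\Gamma\) and \(r\le r_0\), the domain \(D\) agrees with a half-plane in \(B(x,10r)\), except in a strip of width \(\epsilon r\) about a line through \(x\). Here \(\epsilon=C(a+r_0)\) is as small as we wish. This gives the angular bound in (3). The strip is covered by \(C/\epsilon\) discs of radius \(\epsilon r\), and iteration gives (2). For the paths, choose at each dyadic scale \(r\le r_0\) the point of \(\Omega\) at distance \(r\) from \(x\) in the direction normal to the strip. Join consecutive points by segments, and do the same at \(y\). The two chains can be joined at scale \(\min(\abs{x-y},r_0)\), using either the strip at that scale or the fact that \(\Gamma\) is \(O(1/\Lambda)\)-close to a circle.

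 The centres of patches with sizes in \((r,2r]\) are \(r\)-separated and lie within \(r\) of \(\Gamma\). By (2), at most \(C2^{1.01i}\) of them have \(q_P(x)\ge2^{-i}\). This proves the first bound in (4). Two patches with \(q_P(x)>\Lambda^{-1/4}\) have sizes differing by a factor of at least \(\Lambda^{1/4}\), by sparseness. The other patches contribute \(O(\Lambda^{-1/16})\) for each dyadic range of sizes. This proves the second bound.
\end{proof}

Write \(\norm{\cdot}_{y,r}\) for the \(C^{1,1/2}\) norm on the part of a curve in \(B(y,r)\), computed after dilation by \(1/r\). Put \(\beta=0.9\). For a function \(F\) on \(\Gamma\), let \([F]\) be the least constant such that
\[
 \abs{F(x)-F(y)}\le[F]\Bigl(\frac{\min(\abs{x-y},X)}{X^2}\Bigr)^{\beta},
 \qquad X=\min(\jb x,\jb y).
\]

\begin{lemma}[Decay of a correction]
 \label{lem:linear}
 Translate and dilate a sparse configuration so that its smallest patch has centre \(0\) and size \(1\). Let \(f\) be smooth on \(\Gamma\), with \([f]\le1\) and \(\norm{f'}_{C^2(\Gamma\cap B(x,1))}\le\jb x^{-2}\) for \(x\in\Gamma\). Suppose a sheet with strength \(g\) and potential \(e\) satisfies \(\kappa g-e'=f'\). Then \([e+f]\lesssim\kappa\), and
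 \[
  \norm g_{x,1}\lesssim\jb x^{-2\beta}\quad(x\in\Gamma),\qquad
  \abs{\nabla e(z)}+\abs{\nabla^2e(z)}\lesssim\jb z^{-2\beta}\quad(z\notin\Gamma).
 \]
\end{lemma}

\begin{proof}
 The sheet has mass zero. Hence \(e\) is bounded and has single-valued harmonic conjugates \(e^*_{\rm in}\) and \(e^*_{\rm out}\) on the two sides. The Cauchy--Riemann equations give \(g=(e^*_{\rm out}-e^*_{\rm in})'\), so
 \begin{equation}
 \label{eq:conj}
  e+f=\kappa(e^*_{\rm out}-e^*_{\rm in})+\text{const}\qquad\text{on }\Gamma .
 \end{equation}
 Let \(N\) be the least constant with \(\abs{\nabla e(z)}\le Nd(z)^{\beta-1}\jb z^{-2\beta}\) off \(\Gamma\). It is finite, because \(\nabla e\) is bounded and is \(O(\abs z^{-2})\) at infinity.

 We integrate along the paths of Lemma~\ref{lem:geom}(3). At arclength \(\tau\) from the nearer endpoint \(x\), we have \(d(z)\asymp\tau\). Also \(\jb z\gtrsim\tau+\jb x\), since \(d(z)\le\jb z\). The estimate
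 \[
  \int_0^{R}\tau^{\beta-1}(\tau+X)^{-2\beta}\,d\tau\lesssim\min(R,X)^\beta X^{-2\beta}
 \]
 gives \([e^*_{\rm in}]+[e^*_{\rm out}]\lesssim N\). Thus \([e]\le1+C\kappa N\).

 We next show that \(N\lesssim[e]\). Consider an annulus centred on \(\Gamma\) with radii \(r<R\lesssim\diam\Gamma\). Brownian motion crosses it, in either direction, without meeting \(\Gamma\) with probability at most \(C(r/R)^{0.95}\). This is the Carleman--Tsuji estimate \cite[Theorem~III.67]{Tsuji}, which bounds the probability of an outward crossing by \(C\exp(-\pi\int_{2r}^{R/2}d\tau/(\tau\vartheta(\tau)))\) when the circle of radius \(\tau\) meets the domain in angular measure \(\vartheta(\tau)<2\pi\). We apply it on the range of radii covered by Lemma~\ref{lem:geom}(3), and use inversion for inward crossings.

 Subtract from \(e\) its value at a point of \(\Gamma\) farthest from \(0\). Then \(\abs{e(y)}\le[e]\jb y^{-\beta}\) on \(\Gamma\). For \(\abs z\le20\diam\Gamma\), the harmonic measure of \(\Gamma\cap B(0,2^i)\) seen from \(z\) is \(O((2^i/\jb z)^{0.95})\). Summing over \(i\ge0\) gives
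 \begin{equation}
 \label{eq:edecay}
  \abs{e(z)}\lesssim[e]\jb z^{-\beta}.
 \end{equation}
 Let \(\abs z\le10\diam\Gamma\). If \(d(z)\ge\jb z/10\), the required gradient bound follows from \eqref{eq:edecay} by interior estimates. Otherwise let \(x\in\Gamma\) be nearest to \(z\). Start Brownian motion in \(B(z,d(z)/2)\) and stop it on \(\Gamma\cup\partial B(x,\jb z/4)\). It stops at distance comparable to \(2^id(z)\) from \(x\) with probability \(O(2^{-0.95i})\). At such a point,
 \[
  \abs{e-e(x)}\lesssim[e]\bigl(2^id(z)/\jb z^2\bigr)^\beta ,
 \]
 by the definition of \([e]\) or by \eqref{eq:edecay}. Summation and interior estimates again give the gradient bound. For larger \(\abs z\), it follows from the maximum principle for \(z^2\partial_ze\).

 We have proved \(N\lesssim1+\kappa N\), so \(N\lesssim1\) for small \(\kappa\). Now \eqref{eq:conj} gives \([e+f]\lesssim\kappa\). The oscillation of \(e\) on \(B(z,3)\) is \(O(\jb z^{-2\beta})\), and \(\Gamma\) is uniformly \(C^4\) on this scale. The transmission conditions are
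 \[
  e_{\rm in}=e_{\rm out},\qquad \kappa(\partial_ne_{\rm out}-\partial_ne_{\rm in})-e'=f' .
 \]
 On the decaying modes of a flat interface the second has symbol \(-2\kappa\abs\xi-i\xi\). The complementing condition therefore holds uniformly for \(0\le\kappa\le1\). The local \(C^{2,1/2}\) Schauder estimates \cite{ADN}, applied on both sides, give the remaining bounds.
\end{proof}

\begin{proposition}
 \label{prop:factor}
 In a sparse configuration all the strengths \(\gamma_j\) are positive. For \(P=P_j\) and \(\Psi=\Psi_P\), we have
 \begin{gather}
 \label{eq:factor}
  \gamma_j\circ\Psi=\gamma_{j-1}\exp(w_j),\qquad
  \norm{w_j}_{y,\ell_P}\lesssim a\,q_P(y)^{3/2}\quad(y\in\Gamma_{j-1}),\\
 \label{eq:increment}
  \ell_P^{-1}\abs{u_j\circ\Psi-u_{j-1}}+\abs{(\nabla u_j)\circ\Psi-\nabla u_{j-1}}
  \lesssim\lambda_Pq_P^{3/2}\quad\text{off }\Gamma_{j-1}.
 \end{gather}
 Moreover, \(\norm{\log\gamma^r-\log\gamma^r(y)}_{y,r}\lesssim a\) for all \(r\) and \(y\in\Gamma^r\).
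\end{proposition}

\begin{proof}
 Suppose \eqref{eq:factor} holds for indices below \(j\) with a constant \(C_1\). By Lemma~\ref{lem:geom}(4), the \(w_i\) from one dyadic range of sizes have a sum of norm \(O(C_1a)\) on that scale. The recursion used for the curvature then gives the last assertion for \(r\ge\ell_j\), with bound \(O(C_1a)\).

 Normalize so that \(c_j=0\), \(\ell_j=1\) and \(O=I\), and divide strengths and velocities by \(\gamma_{j-1}(0)\). To compare \(\gamma_{j-1}\) at \(y\) and at \(0\), remove the patches of size at most \(\jb y\) and use the bound just obtained at that scale. If \(C_1a\) is small, this gives
 \begin{equation}
 \label{eq:slow}
  \abs{\log\gamma_{j-1}(y)}\le1+0.01\log\jb y,\qquad
  \norm{\log\gamma_{j-1}-\log\gamma_{j-1}(y)}_{y,1}\le1 .
 \end{equation}
 In particular \(\omega_{j-1}(B(0,R))\lesssim R^{1.02}\) for \(R\ge1\). The rest of the argument uses only these bounds, so its constants do not depend on \(C_1\).

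 Let \(L\) be the linear function with \(\nabla^\perp L=\dot c_j\). The field \(\partial_t\Psi\circ\Psi^{-1}\) has stream function \(H=H_s+L-L\circ\Psi^{-1}\). For a parametrized moving curve \(z(\sigma,t)\), normal velocity times arclength is \(\det(z_t,z_\sigma)\,d\sigma\). Since \(\det D\Psi=1\), this form on \(\Gamma_j\) is the image of the one on \(\Gamma_{j-1}\), minus \(dH\). Let \(\omega^\sharp=\Psi_*\omega_{j-1}\) have potential \(\psi^\sharp\), and let \(\omega_j-\omega^\sharp\) have strength \(g\) and potential \(e\). Comparing the two equations \eqref{eq:sheet} gives
 \begin{equation}
 \label{eq:f}
  \kappa g-e'=f',\qquad f=\psi^\sharp-\psi_{j-1}\circ\Psi^{-1}-H .
 \end{equation}

 Take a cutoff \(\chi\) equal to one on \(B(0,5)\) and supported in \(B(0,6)\). Let \(\psi_{\rm far}\) be the potential of \((1-\chi)\omega_{j-1}\). The velocity of \(\chi\omega_{j-1}\) is a Cauchy integral of a \(C^{1,1/2}\) density on a \(C^4\) arc. It is bounded in \(C^1\) on either side, and so is the velocity of \(\chi\omega^\sharp\). By \eqref{eq:motion}, \(\nabla(\psi_{\rm far}-L)(0)=O(1)\). The growth bound on \(\omega_{j-1}\) controls the derivatives of \(\psi_{\rm far}\) of order at least two on \(B(0,4)\). For \(x\in\Gamma_{j-1}\),
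 \begin{align*}
  f(\Psi x)={}&\frac1{2\pi}\int\log\frac{\abs{\Psi x-\Psi y}}{\abs{x-y}}\,\chi(y)\,d\omega_{j-1}(y)\\
  &+(\psi_{\rm far}-L)(\Psi x)-(\psi_{\rm far}-L)(x)-H_s(\Psi x).
 \end{align*}
 The second line is supported in \(B(0,1)\) and is \(O(a)\) in \(C^3\). For \(\abs x\le10\), the kernel in the first line is \(O(a)\) in \(C^3\) as a function of the two arclength parameters. For \(\abs x\ge2\), only \(\abs y\le1\) contributes, and the integral is the restriction of a harmonic function of size \(O(a/\abs x)\). Thus Lemma~\ref{lem:linear} applies to \(f/(Ca)\).

 The strength of \(\omega^\sharp\) at \(\Psi y\) is \(\gamma_{j-1}(y)\) times a factor that is \(1+O(a)\) in \(C^2\) and equals one for \(\abs y\ge1\). By Lemma~\ref{lem:linear} and \eqref{eq:slow}, the relative contribution of \(g\) has local norm \(O(a\jb y^{-1.79})\). This proves positivity and \eqref{eq:factor} with an absolute constant, which we take as \(C_1\).

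 On \(B(0,4)\), both \(u_{j-1}-\dot c_j\) and \(u_j-\dot c_j\) are bounded together with their gradients. Outside this disc, \(\Psi\) is the identity and \(u_j-u_{j-1}=\nabla^\perp e+\nabla^\perp(\psi^\sharp-\psi_{j-1})\). The last potential belongs to a measure of mass zero and bounded variation in the unit disc. Lemma~\ref{lem:linear} now gives \eqref{eq:increment}.
\end{proof}

From now on \(a\) and the stroke are fixed. Call \(A=(x,r)\) a \emph{location} if \(d(x)\le2r\) and \(r\le10\). Every patch is a location. Let \(G(A)\) and \(U(A)\) be the values of \(\gamma^r\) and \(u^r\) at a point of \(\Gamma^r\) nearest to \(x\). In particular \(G(P)=\lambda_P\ell_P\).

\begin{corollary}
 \label{cor:sums}
 There is \(\delta=O(1/\log\Lambda)\) such that the following assertions hold for every sparse configuration and all locations \(A=(x,r)\) and \(B\).
 \begin{enumerate}
 \item We have \(G(B)+\abs{U(B)-U(A)}\lesssim\Theta(A,B)^\delta G(A)\).
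 \item Let \(\mu\) be either the measure giving mass \(\lambda_P\) to each patch, or the measure \(\omega^\ell(dc)\,\ell^{-3}d\ell\) on pairs with \(\ell\le1/\Lambda\). For \(K\ge1\),
 \[
  \int_{\Theta(A,B)\ge K}k(A,B)\,\Theta(A,B)^\delta\,d\mu(B)\lesssim K^{-1/3}\,G(A)/r .
 \]
 \item For \(y,z\in\overline D\),
 \[
  \abs{u(y)-u(z)}\lesssim\sum_P\lambda_P\min(\ell_P,\abs{y-z})\bigl(q_P(y)^{3/2}+q_P(z)^{3/2}\bigr).
 \]
 \item We have \(\omega(B(x,r))\lesssim rG(A)\lesssim r^{1-\delta}\).
 \end{enumerate}
\end{corollary}

\begin{proof}
 We sum \eqref{eq:factor} and \eqref{eq:increment} along successive preimages of a point. By Lemma~\ref{lem:geom}(1), taking preimages under patches no larger than \(P\) changes \(q_P\) by a bounded factor. Since \(u_0=0\) in \(D_0\),
 \begin{equation}
 \label{eq:grad}
  \abs{\nabla u^r}\lesssim\sum_{\ell_P>r}\lambda_Pq_P^{3/2}\quad\text{in }D^r .
 \end{equation}
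 Outside \(D^r\) the same bound holds with a constant added.

 For the bound on \(G\) in (1), let \(R\) be the numerator of \(\Theta(A,B)\) and remove the patches of size at most \(R\). By Lemma~\ref{lem:geom}(4), the logarithm of the strength at each of the two points changes by \(O(1+\log\Theta/\log\Lambda)\). The two resulting values of \(\gamma^R\) are comparable.

 For (2), group the pairs \(B=(c,\ell)\) by the dyadic sizes \(\sigma\) of \(\ell\) and \(R\) of \(r+\ell+\abs{x-c}\). On one group \(\Theta\asymp R/\min(r,\sigma)\). By Lemma~\ref{lem:geom}(2), both measures give the group mass \(O((R/\sigma)^{1.01}\Theta^\delta G(A)/\sigma)\). Its contribution is at most a constant times
 \[
  \frac{G(A)}r\,\min\Bigl(1,\frac r\sigma\Bigr)\Bigl(\frac\sigma R\Bigr)^{0.49}\Theta^{2\delta}
  \lesssim\frac{G(A)}r\,\Theta^{-0.49+2\delta}.
 \]
 There are \(O(i)\) groups with \(\Theta\asymp2^i\), and (2) follows.

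 By \eqref{eq:grad} and (2), \(\abs{\nabla u^r}\lesssim G(A)/r\) on either side of \(\Gamma^r\) in \(B(x,10r)\). For the bound on \(U\), remove patches as before and use this Lipschitz bound at scale \(R\). Each removed patch changes the velocity by \(O(G(P)q_P^{3/2})\), which is \(O(\Theta(A,B)^{C\delta}G(A)q_P^{4/3})\). Lemma~\ref{lem:geom}(4) completes (1), after \(\delta\) is multiplied by a constant. The proof of (2) is unaffected by this change.

 For (3), put \(R=\abs{y-z}\). Use the first term of \eqref{eq:increment} for patches of size at most \(R\). Then integrate \eqref{eq:grad} along a path of length \(O(R)\) from \(y^R\) to \(z^R\) in \(\overline{D^R}\).

 For (d), that is, the last assertion, note that \(3/2<2\) gives
 \begin{equation}
 \label{eq:average}
  r^{-2}\int_{B(x,2r)}q_P^{3/2}\lesssim\Bigl(\frac{\ell_P}{r+\ell_P+\abs{x-c_P}}\Bigr)^{3/2}.
 \end{equation}
 The oscillation of \(u^r\) on \(B(x,3r)\), including its jump, is \(O(G(A))\). By \eqref{eq:increment}, \eqref{eq:average} and (2), the mean of \(\abs{u(z)-u^r(z^r)}\) over \(B(x,2r)\) is also \(O(G(A))\). Testing \(\omega=\operatorname{curl}u\) against a cutoff gives \(\omega(B(x,r))\lesssim rG(A)\). Comparison with \((x,10)\) gives \(G(A)\lesssim r^{-\delta}\).
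\end{proof}

\section{Random strokes and pairs of particles}
\label{sec:random}

Start with the empty configuration and let it move by \eqref{eq:motion}. Delete a patch when its phase reaches one. Propose new patches, of phase zero, with intensity
\begin{equation}
 \label{eq:intensity}
 \Lambda^{-4}\,\omega^\ell(dc)\,\ell^{-3}d\ell\,dt,\qquad \ell_*\le\ell\le1/\Lambda .
\end{equation}
The rotation of a proposed patch takes the upward direction to the inner normal of \(\Gamma^\ell\) at \(c\). Each of the two strokes has probability \(1/2\). Accept the proposal if it has \(\Theta\ge2\Lambda\) to every patch present. Insertions and deletions do not change the sheets, because a stroke is the identity near its ends.

The configuration stays sparse. Indeed, as long as it is sparse, Corollary~\ref{cor:sums}(1) gives \(\abs{\frac d{dt}\Theta(P,P')}\lesssim\lambda_P\Theta^\delta\), where \(P\) is the smaller patch. This is \(O(\lambda_P)\) when \(\Theta\le2\Lambda\). Since \(\int\lambda_P\,dt\le1\), the value of \(\Theta\) cannot fall below \(2\Lambda-C\). For fixed \(\ell_*\), the rate of proposals is bounded. We obtain a Markov process on \([0,T]\), and for almost every realization \(\omega_t\) is an absorbing sheet of mass one with positive strength.

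\subsection{The height of a particle}

For \(x\in\overline D\), put
\[
 h_0(x)=\Bigl(\frac94\int_{\R^2\setminus D}\abs{z-x}^{-5}\,dz\Bigr)^{-1/3},\qquad
 h=\max(h_0,\ell_*).
\]
In a half-plane, \(h_0\) is the distance to the boundary. In our domains \(d/2\le h_0\lesssim d\), so \(A=(x,h(x))\) is a location. Write
\[
 \nu=G(A)/h,\qquad k_P=k(A,P),\qquad \Theta_P=\Theta(A,P).
\]
The number \(\nu\) is the local turnover rate. Since \(h\lesssim\ell_P+\abs{x-c_P}\), we have \(k_P\asymp\min(1,\ell_P/h)\,q_P(x)^{3/2}\). Covering \(\Gamma^r\) by discs of radius \(r\), and using that \(\omega^r\) has mass one, gives
\begin{equation}
 \label{eq:occupation}
 \int_{\{x\in D:\ r\le h(x)\le2r\}}\nu\,dx\lesssim1 .
\end{equation}
Call two points \(x,\tilde x\in\overline D\) \emph{close} if \(0<\abs{x-\tilde x}\le h(x)/\Lambda\). All the quantities above will refer to the first point of a pair.

\begin{lemma}
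 \label{lem:rates}
 Along a trajectory in \(D\),
 \[
  \Bigl|\frac d{dt}\log h\Bigr|\lesssim\sum_P\lambda_Pk_P+\kappa\nu\lesssim\nu,\qquad
  \Bigl|\frac d{dt}k_P\Bigr|\lesssim\lambda_Pk_P\Theta_P^\delta .
 \]
 The first estimate also holds for \(\log\abs{x-\tilde x}\) while two trajectories are close.
\end{lemma}

\begin{proof}
 Corollary~\ref{cor:sums}(2) gives \(\sum\lambda_Pk_P\lesssim\nu\). Where \(h_0<\ell_*\), the height is constant, and the assertion about pairs is Corollary~\ref{cor:sums}(3). Suppose \(h=h_0\) and put
 \[
  \Xi=h^3\int_D\abs{u(z)-u(x)}\,(h+\abs{z-x})^{-6}\,dz .
 \]
 Use Corollary~\ref{cor:sums}(3), the inequality \(\min(\ell,R)/(h+R)\le\min(1,\ell/h)\), and \eqref{eq:average} on dyadic discs. They give \(\Xi\lesssim\sum\lambda_Pk_P\). Since \(u\) is harmonic in \(D\), we have \(\abs{\nabla u}\lesssim\Xi\) on \(B(x,d(x)/2)\). This proves the assertion about pairs.

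 By \eqref{eq:sheet}, the time derivative of the integral defining \(h_0\) is
 \[
  -\int_\Gamma\abs{z-x}^{-5}(u(z)-u(x))\cdot n-\kappa\int\abs{z-x}^{-5}\,d\omega(z).
 \]
 The divergence theorem in \(D\), with the kernel \(\max(\abs{z-x},d(x))^{-5}\), bounds the first term by \(Ch^{-3}\Xi\). Parts (4) and (1) of Corollary~\ref{cor:sums} bound the second by \(Ch^{-3}\kappa\nu\). This proves the estimate for \(h\).

 Removing the patches of size at most \(h\) shows that \(\abs{u(x)-U(A)}\lesssim G(A)\). Hence
 \[
  \abs{u(x)-\dot c_P}+\abs{\dot h}\lesssim\Theta_P^\delta G(P)=\Theta_P^\delta\lambda_P\ell_P .
 \]
 The derivatives of \(\log k_P\) in \(x-c_P\) and in \(h\) are \(O(1/\ell_P)\), which gives the estimate for \(k_P\).
\end{proof}

\subsection{Kicks}

For a pair of trajectories, put
\[
 Z=2\log h-\log\abs{x-\tilde x}.
\]
Say that the height is \emph{in range} if \(\Lambda\ell_*\le h\le\Lambda^{-2}\). A time is \emph{blocked} if some patch already present has \(\Theta_P\le\Lambda^2\). It is \emph{free} if it is not blocked and the height is in range.

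Fix a constant \(K\). A \emph{kick} is a patch born at a free time with \(\Theta_P\le K\). At its birth put
\[
 \xi=O^{-1}(x-c)/\ell,\qquad v=O^{-1}(\tilde x-x)/\abs{\tilde x-x}.
\]
Let \(J_P\) be \(J(\xi,v)\) or \(J^*(\xi,v)\), according to its stroke. The compact sets
\[
 E_K=\{\xi\in\Hp:1+\xi_2+\abs\xi\le K\min(1,\xi_2)\}
\]
increase to \(\Hp\).

\begin{lemma}
 \label{lem:kick}
 Fix \(K\) and let \(\Lambda\to\infty\). The following assertions hold uniformly in \(\ell_*\), the realization and the particles.
 \begin{enumerate}
 \item At a free time, the intensity of kicks in the variable \(\xi\), divided by \(\Lambda^{-4}\nu\), converges weakly to Lebesgue measure on \(E_K\). The rotations of the possible kicks differ by \(o(1)\).
 \item All times during the life of a kick are blocked. If the kick ends before \(T\) and the pair is close throughout its life, then \(Z\) changes by \(J_P+o(1)\) over that interval.
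 \end{enumerate}
\end{lemma}

\begin{proof}
 At a free time, a proposal with \(\Theta_P\le K\) has \(\Theta\ge\Lambda^2/K\) to every patch present, so it is accepted. Patches with sizes between \(h/K\) and \(\Lambda h\) have \(q_P(x)=O(K/\Lambda)\). Thus, for \(h/K\le\ell\le Kh\), the curve \(\Gamma^\ell\) coincides near \(x\) with \(\Gamma^{\Lambda h}\), which is asymptotically straight on the scale \(h\). Proposition~\ref{prop:factor} and the first bound of Lemma~\ref{lem:geom}(4) show that \(\gamma^\ell=(1+o(1))G(A)\) there. Smaller patches within distance \(\Lambda^{1/2}h\) have size \(o(h)\). Hence the distance from \(x\) to the limiting line is \((1+o(1))h\). If \(\tau\) is the coordinate of \(x-c\) along that line, the limiting change of variables is \(\xi=(\tau,h)/\ell\). It takes \(G(A)\,d\tau\,\ell^{-3}d\ell\) to \(\nu\,d\xi\). This proves (1).

 For (2), use the space variable \(O^{-1}(z-c(t))/\ell\), and use the phase \(s\) as time. Velocities are then measured relative to \(\dot c\) and in units of \(G(P)\), as in the proof of Proposition~\ref{prop:factor}. At a given time write \(P=P_j\). Sparseness and Corollary~\ref{cor:sums}(2) give
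 \begin{equation}
 \label{eq:isolated}
  \sum_{P'\ne P}\lambda_{P'}k(P,P')=o(\lambda_P).
 \end{equation}
 By \eqref{eq:grad} and \eqref{eq:motion}, \(\nabla(\psi_{j-1}-L)\to0\) on bounded parts of \(\overline{D_{j-1}}\). Since \(\kappa\to0\), the normal velocity of \(\Gamma^\ell=\Gamma_{j-1}\) tends to zero on bounded sets. On such sets this curve coincides with \(\Gamma^{\sqrt\Lambda\,\ell}\), by sparseness, so its curvature tends to zero. At birth it is tangent to the real axis. Therefore \(D_{j-1}\to\Hp\) locally, uniformly in \(s\).

 By \eqref{eq:f} and the bound \([e+f]\lesssim\kappa\),
 \[
  \psi_j-L=H_s+(\psi_{j-1}-L)\circ\Phi_s^{-1}+\text{const}+O(\kappa)\qquad\text{on }\Gamma_j .
 \]
 By \eqref{eq:increment}, \(\abs{\nabla(\psi_j-L)}\le C\jb z^{-3/2}+o(1)\) on bounded parts of \(D_j\). After subtracting constants, every subsequential limit of \(\psi_j-L\) is thus a bounded harmonic function on \(\Phi_s(\Hp)\) with boundary values \(H_s\). It equals \(\phi_s\). The argument applies along any convergent sequence of phases, so the convergence is uniform in \(s\).

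 The smaller patches move bounded parts of the boundary by \(o(1)\). By \eqref{eq:increment} and \eqref{eq:isolated}, they change the velocity by \(o(1)\) on compact subsets of \(\Phi_s(\Hp)\). The full velocity is harmonic there, so it converges to \(\nabla^\perp\phi_s\) with all derivatives.

 Consequently \(x\) follows the model trajectory starting at \(\xi\), which stays a positive distance from the boundary. In particular \(\Theta_P\) stays bounded in terms of \(K\), and these times are blocked. The rescaled height tends to \(\xi_2\) at the start and to \(S_2(\xi)\) at the end. A close pair has rescaled distance \(o(1)\), so this distance is multiplied by \(\abs{DS(\xi)v}+o(1)\).
\end{proof}

For a trajectory defined on \([t,T]\), let \(L_t\) be the integral of \(\nu\) over those times in \([t,T]\) at which its height is out of range.

\begin{proposition}
 \label{prop:tail}
 There is \(\theta>0\) with the following property for all large \(\Lambda\). Condition on the process up to time \(t\), and take two points of \(\overline{D(t)}\). For every real \(b\), the probability that their trajectories are close throughout \([t,T]\) and
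 \[
  Z(T)-Z(t)\ge\tfrac12\log(1/h(t))+L_t+b
 \]
 is at most \(Ce^{-\theta b}\).
\end{proposition}

\begin{proof}
 We first bound the change of \(Z\) by a sum of terms known at the births of the patches. Let \(I_P\) be the integral of \(\lambda_Pk_P\) over the part of the life of \(P\) in \([t,T]\). Let \(k_P^0\) be the value of \(k_P\) at the start of that part. Clearly \(I_P\le1\).

 Since \(\delta=O(1/\log\Lambda)\), the factor \(\Theta_P^\delta\) is bounded when \(\Theta_P\le\Lambda^{18}\). Lemma~\ref{lem:rates} and Gronwall's inequality in the phase give
 \[
  I_P\le\sup k_P\lesssim k_P^0+\int\lambda_Pk_P\Theta_P^\delta\,\mathbf 1_{\{\Theta_P>\Lambda^{18}\}}\,dt' .
 \]
 By Corollary~\ref{cor:sums}(2), every family \(\mathcal P\) of patches satisfies
 \begin{equation}
 \label{eq:charge}
  \sum_{P\in\mathcal P}I_P\lesssim\sum_{P\in\mathcal P}k_P^0+\Lambda^{-6}\int_t^T\nu .
 \end{equation}
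 For the patches already present at time \(t\), Lemma~\ref{lem:geom}(4) gives
 \begin{equation}
 \label{eq:initial}
  \sum k_P^0\lesssim1+\abs{\log h(t)}/\log\Lambda .
 \end{equation}
 A patch with \(\Theta_P\le\Lambda^2\) has \(G(P)\asymp G(A)\), and hence \(\lambda_Pk_P\gtrsim\nu\Theta_P^{-3/2}\ge\Lambda^{-3}\nu\). Thus
 \begin{equation}
 \label{eq:blocked}
  \Lambda^{-4}\int_t^T\nu\,\mathbf 1_{\rm blocked}\lesssim\Lambda^{-1}\sum_PI_P .
 \end{equation}

 Let \(\eta>0\) and \(C_2,C_3\) be constants. For a patch born after \(t\), put \(Y_P=J_P+\eta\) if it is a kick, and \(Y_P=C_2k_P^0\) otherwise. Define
 \[
  M_\tau=\sum_{P\text{ born in }(t,\tau]}Y_P
   +\int_t^\tau\bigl(\Lambda^{-5}-C_3\Lambda^{-4}\mathbf 1_{\text{not free}}\bigr)\nu .
 \]
 Suppose the pair is close on \([t,T]\). The lives of the kicks are disjoint by Lemma~\ref{lem:kick}(2). Use that lemma during the completed kicks, and Lemma~\ref{lem:rates} at all other times. The result is
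 \[
  Z(T)-Z(t)\le\sum_{\text{completed kicks}}(J_P+\eta/2)+C\sum_{\text{other }P}I_P+C\kappa\int_t^T\nu .
 \]
 Add \(C_3\) times \eqref{eq:blocked}. For large \(\Lambda\), this costs at most \(\eta/2\) for each completed kick and at most \(I_P\) for each other patch. There is at most one unfinished kick, and it contributes \(O(1)\). Apply \eqref{eq:charge} and \eqref{eq:initial} to the remaining patches. If \(C_2\) is large enough, independently of \(K,\eta,C_3\), we obtain for large \(\Lambda\)
 \begin{equation}
 \label{eq:pathwise}
  Z(T)-Z(t)\le M_T+L_t+\tfrac12\log(1/h(t))+C .
 \end{equation}

 We now choose the constants so that \(\exp(\theta M_\tau)\) is a supermartingale. The number \(Y_P\) is bounded, and is determined by the proposal and the state just before it. Let \(\mu_\tau\) be the intensity of accepted proposals. By Corollary~\ref{cor:sums}(2), the proposals with \(\Theta_P>K\) contribute \(O(C_2K^{-1/3}\Lambda^{-4}\nu)\) to \(\int Y\,d\mu_\tau\). Choose \(K\) so that this is at most \(c_0\Lambda^{-4}\nu\), and so that \(\frac12\int_{E_K}(J+J^*)\le-3c_0\) for every \(v\). This is possible by Proposition~\ref{prop:stroke}. Choose \(\eta\) with \(\eta\abs{E_K}\le c_0/2\). Lemma~\ref{lem:kick}(1) gives, for large \(\Lambda\),
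 \[
  \int Y\,d\mu_\tau\le-c_0\Lambda^{-4}\nu\qquad\text{at free times}.
 \]
 At all times \(\int\abs Y\,d\mu_\tau\lesssim\Lambda^{-4}\nu\). Take \(\theta\) small and \(C_3\) large, both independently of \(\Lambda\). Then, for large \(\Lambda\),
 \[
  \int(e^{\theta Y}-1)\,d\mu_\tau
  +\theta\bigl(\Lambda^{-5}-C_3\Lambda^{-4}\mathbf 1_{\text{not free}}\bigr)\nu\le0 .
 \]
 The compensation formula for point processes gives \(\E e^{\theta M_T}\le1\). The assertion follows from \eqref{eq:pathwise} and Markov's inequality.
\end{proof}

\section{Two solutions with the same initial datum}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Fix \(\Lambda\) so large that Proposition~\ref{prop:tail} holds, \(\delta\le\min(\delta_0,1/2)\), and \(\delta(q-1)<1\). Constants may now depend on \(\Lambda\), but not on \(\ell_*\).

 Given \(\epsilon>0\), divide the plane into squares \(Q\) of side \(\epsilon\). For each realization define a measure on triples \((t_0,x,\tilde x)\) by
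 \[
  d\mathfrak m=\kappa\,dt_0\sum_Q
  \frac{\mathbf 1_Q(x)\,\omega_{t_0}(dx)\ \mathbf 1_Q(\tilde x)\,\omega_{t_0}(d\tilde x)}{\omega_{t_0}(Q)},
 \]
 omitting squares of mass zero. Its total mass is \(3\pi\). Each triple determines two trajectories that enter \(D\) at time \(t_0\). By Lemma~\ref{lem:sheet}, the distribution of either trajectory at any fixed time is bounded by Lebesgue measure.

 We discard three sets of triples, each of \(\mathfrak m\)-measure at most one.
 \begin{enumerate}
 \item The triples with \(\abs{x-\tilde x}\le\ell_*\) at entry. By Corollary~\ref{cor:sums}(4) their measure is \(O(\epsilon^{-2}\ell_*^{1/2})\), and we choose \(\ell_*\) accordingly.
 \item The triples with \(h(x(T))<h_*:=1/100\). The final positions then lie within \(2h_*+O(1/\Lambda)\) of the circle of radius two.
 \item The triples with \(L_{t_0}>L_*\). By \eqref{eq:occupation}, \(\int L_{t_0}\,d\mathfrak m\le CT\log\Lambda\), and we take this bound as \(L_*\).
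 \end{enumerate}
 Let \(0<\zeta<h_*/(2\Lambda)\). Call a remaining triple \emph{bad} if \(\abs{x(T)-\tilde x(T)}\le\zeta\).

 For a bad triple, the ratio \(\abs{x-\tilde x}/h\) starts above one and ends below \(1/(2\Lambda)\). After the last time at which it equals \(1/\Lambda\), the pair is close. Let \(\mathcal T\) be the set of later times at which the ratio is at least \(1/(2\Lambda)\). Lemma~\ref{lem:rates} gives \(\int_{\mathcal T}\nu\gtrsim1\). For \(t\in\mathcal T\),
 \[
  Z(T)-Z(t)-L_t\ge\log\frac1{h(t)}+\log\frac{h_*^2}{2\Lambda\zeta}-L_* .
 \]
 By Proposition~\ref{prop:tail}, the conditional probability that a given pair stays close after time \(t\) and satisfies this inequality is \(O(\zeta^\theta h(t)^{\theta/2})\). The restriction of \(\mathfrak m\) to \(t_0\le t\), and the positions of those pairs at time \(t\), are determined by the process up to time \(t\). Fubini's theorem and \eqref{eq:occupation} therefore give
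 \[
  \E\,\mathfrak m(\text{bad})\lesssim\zeta^\theta\,\E\int_0^T\!\!\int_{D(t)}\nu\,h^{\theta/2}\,dx\,dt\lesssim\zeta^\theta .
 \]
 Fix \(\zeta\), independently of \(\epsilon\), so that this expectation is at most one. Since \(3\pi-4>1\), for each \(\epsilon\) some realization satisfies
 \[
  \mathfrak m\{\abs{x(T)-\tilde x(T)}>\zeta\}\ge1 .
 \]

 Partition \(B(0,3)\) into finitely many Borel sets of diameter less than \(\zeta\). Along a sequence \(\epsilon\to0\), there are two distinct members \(F,\tilde F\) for which the triples with \(x(T)\in F\) and \(\tilde x(T)\in\tilde F\) have measure bounded below. Restrict \(\mathfrak m\) to these triples. Let \(\rho_\epsilon(t)\) be the distribution of \(x(t)\), with the trajectory continued backwards outside \(D\) before time \(t_0\). Let \(\tilde\rho_\epsilon(t)\) be the distribution of the path that follows \(x\) before \(t_0\) and \(\tilde x\) afterwards.

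 The parts before and after entry lie on opposite sides of the sheet, so both densities take values in \([0,1]\). Their supports lie in a fixed disc, since the velocities \(u_\epsilon\) are uniformly bounded outside \(B(0,3)\). They agree at time zero, and at time \(T\) they are carried by \(F\) and \(\tilde F\). The first solves \eqref{eq:CE} for \(u_\epsilon\). The second solves it with an error whose value on a test function \(\varphi\) is
 \[
  \int\bigl(\varphi(t_0,\tilde x)-\varphi(t_0,x)\bigr)\,d\mathfrak m=O(\epsilon\norm{\nabla\varphi}_\infty).
 \]

 Corollary~\ref{cor:sums}(4) bounds the vorticity of a disc of radius \(r\) by \(Cr^{1-\delta}\). Interpolation with the total mass gives
 \[
  r^{-1}\norm{\omega_t(B(\cdot,r))}_{L^q}\lesssim r^{(1-\delta(q-1))/q}.
 \]
 Summing over dyadic \(r\le1\), and using \(q>2\) at infinity, bounds \(u_\epsilon\) in \(L^\infty_tL^q_x\). Pass to a subsequence along which the vorticities converge weakly as measures on space-time. The limit has the form \(\omega_t\,dt\), where the \(\omega_t\) are probability measures with the same bounds. Let \(u\) be its velocity.

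 The equations make \(\rho_\epsilon\) and \(\tilde\rho_\epsilon\) weakly equicontinuous in time. We may assume that they converge weakly, uniformly in \(t\), to functions \(\rho\) and \(\tilde\rho\). With \(\mathcal K(x)=x^\perp/(2\pi\abs x^2)\),
 \[
  \iint\rho_\epsilon u_\epsilon\cdot\nabla\varphi\,dx\,dt
  =-\sum_{i=1}^2\iint\mathcal K_i*(\rho_\epsilon\partial_i\varphi)\,d\omega_{\epsilon,t}\,dt .
 \]
 Since \(\mathcal K\) is locally integrable and the densities are bounded, the convolutions converge locally uniformly in \((t,x)\). We can therefore pass to the limit, and likewise for \(\tilde\rho_\epsilon\). Both \(\rho\) and \(\tilde\rho\) solve \eqref{eq:CE} for \(u\). They have the same nonzero initial datum, and at time \(T\) they are carried by the disjoint sets \(F\) and \(\tilde F\).

 Finally, divide time by \(T\) and lengths by \(T^{1/2}\). This preserves \eqref{eq:BS}, \eqref{eq:CE} and the mass of the vorticity, and puts its support in the unit disc.
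\end{proof}

\section{Comparison with Sobolev and BV fields}
\label{sec:comparison}

By \cite{CNSS}, the measures in Theorem~\ref{thm:main} cannot be absolutely continuous for almost every time. Thus, for bounded solutions, uniqueness holds for integrable vorticity and fails as soon as a singular part is allowed. For the full gradient the situation is different, since Ambrosio's theorem \cite{Ambrosio} covers singular measures.

Depauw's counterexample \cite{Depauw} treats one scale at a time. Each scale costs a fixed amount of total variation, and also of vorticity, so the mass of the vorticity is not integrable in time. The counterexamples of Modena and Sz\'ekelyhidi \cite{MS} have Sobolev fields and necessarily use unbounded densities.

Bou-Rabee and Cooperman \cite{BRC} recently disproved Bressan's mixing conjecture. They reach the scale \(\epsilon\) at a total variation cost of order \(\log(1/\epsilon)/\log\log(1/\epsilon)\). By Ambrosio's theorem that cost must tend to infinity. In our construction the time integral of the total vorticity does not depend on the number of scales.

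Theorem~\ref{thm:main} concerns the linear equation. We do not claim that \(u\) is bounded, or that it solves the Euler equations. The theorem shows that a uniqueness result for scalars carried by Delort's solutions would have to use more than the sign, the mass and the local energy of the vorticity.

\section*{Use of Artificial Intelligence}

An AI model found the arguments and wrote this article. The text has not been refereed.

\end{document}
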